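\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\rL}{\operatorname{L}}
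\newcommand{\B}{\operatorname{B}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Yh}{\widehat{Y}}
\newcommand{\Wh}{\widehat{W}}

\begin{document}
\begin{center}
{\LARGE\bf Rigid actions of arbitrary non-amenable groups,\vspace{0.5ex}\\ with prescribed quotient}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent A measure preserving action $\Gamma \actson (X,\mu)$ is rigid if the inclusion $\rL^\infty(X) \subset \rL^\infty(X) \rtimes \Gamma$ has the relative property (T). We prove that every countable non-amenable group $\Gamma$ has free mixing rigid actions, which solves a problem of Popa. In fact, every ergodic action of $\Gamma$ is a quotient of continuum many free ergodic actions that are rigid on each non-amenable subgroup and whose II$_1$ factors do not embed into one another. This follows from an algebraic construction: every countable $\Gamma$-module embeds into a module $V$ such that $V \subset V \rtimes \Lambda$ has the relative property (T) for all non-amenable subgroups $\Lambda < \Gamma$.
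\end{abstract}

\section{Introduction}

A measure preserving (m.p.) action $\Gamma \actson (X,\mu)$ of a countable group on a probability space is called \emph{rigid} if $\rL^\infty(X) \subset \rL^\infty(X) \rtimes \Gamma$ has the relative property (T) of Popa (\cite{P-Betti}). The model example is $\SL_2(\Z) \actson \T^2$. By a theorem of Burger (\cite{burger}), this action stays rigid on every non-amenable subgroup of $\SL_2(\Z)$. Rigid actions gave the first II$_1$ factors with trivial fundamental group (\cite{P-Betti}), the first uncountable families of non orbit equivalent actions of free groups (\cite{GP}), and the first separable II$_1$ factors whose fundamental group is an uncountable proper subgroup of $\R_+$ (\cite{PV}).

An amenable group has no rigid action on a non-atomic space. Popa asked in \cite[Problem 5.10.2]{P-Betti} which groups admit a free ergodic rigid action, and in particular whether all property (T) groups do. Such actions are known for large classes of linear groups. They come from modules of finite rank (\cite{valette}, \cite{fernos}) and from homogeneous spaces (\cite{IS}, \cite{bouljihad}). They are also known for all non-amenable free products (\cite{gab}), and Ioana proved that every ergodic non-amenable subrelation of the orbit relation of $\SL_2(\Z) \actson \T^2$ is rigid (\cite{ioana-rel}). For a general non-amenable group, the best available result has been, as far as we know, a weaker one: co-induction and the Gaboriau--Lyons theorem (\cite{GL}) give actions for which some diffuse \emph{subalgebra} of $\rL^\infty(X)$ has the relative property (T) (\cite{ioana-oe}, \cite{epstein}; see also \cite{BHI}, \cite{gardella-lupini}).

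We show that amenability is the only obstruction, and that the analogue of Burger's theorem holds for every non-amenable group.

\begin{theorem}\label{main-theorem}
Let $\Gamma$ be a countable non-amenable group and $\Gamma \actson (Z,\eta)$ any ergodic m.p.\ action, possibly on a single point. There is a family $(\si_i)_{i \in I}$, of the cardinality of the continuum, of free ergodic m.p.\ actions $\si_i : \Gamma \actson (X_i,\mu_i)$ such that the following holds.
\begin{itemize}
\item Each $\si_i$ is rigid, and so is its restriction to every non-amenable subgroup of $\Gamma$.
\item Each $\si_i$ has $\Gamma \actson Z$ as a quotient, and the representation of $\Gamma$ on $\rL^2(X_i) \ominus \rL^2(Z)$ is contained in a multiple of the regular representation. In particular, if $Z$ is a point, then $\si_i$ is mixing and has spectral gap.
\item For $i \neq j$, the II$_1$ factor $M_i = \rL^\infty(X_i) \rtimes \Gamma$ does not embed into any amplification of $M_j$. A given separable II$_1$ factor contains copies of at most countably many of the $M_i$.
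\end{itemize}
\end{theorem}

All the $\si_i$ are given by invariant measures on a single compact abelian group, on which $\Gamma$ acts by automorphisms. Its dual group yields the following statement, in which a $\Gamma$-module is a countable abelian group with an action of $\Gamma$ by automorphisms.

\begin{theorem}\label{thm.modules}
Let $\Gamma$ be a countable non-amenable group. Every $\Gamma$-module $U$ embeds into a finitely generated $\Gamma$-module $V$ with the following properties.
\begin{itemize}
\item For every non-amenable subgroup $\Lambda < \Gamma$, the pair $V \subset V \rtimes \Lambda$ has the relative property (T).
\item Every non-zero element of $V/U$ has a finite stabilizer in $\Gamma$.
\end{itemize}
\end{theorem}

It follows that every infinite property (T) group has free mixing actions whose II$_1$ factors have property (T), and that the groups giving rise to HT Cartan subalgebras are exactly the non-amenable groups with the Haagerup property. Every non-amenable group also has a rigid outer action on the hyperfinite II$_1$ factor (Corollary \ref{cor.factors}), and every non-amenable ergodic m.p.\ equivalence relation has a rigid class-bijective extension (Theorem \ref{thm.relations}).

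Ioana and Vaes showed in \cite{IV} that a rigid action can have a non-rigid quotient. By Theorem \ref{main-theorem}, every ergodic action of a non-amenable group is a quotient of a rigid one. That a non-amenable group has uncountably many actions which are not orbit equivalent, or have non-isomorphic II$_1$ factors, is due to Epstein and Ioana (\cite{epstein}, \cite{ioana-oe}). Our proof of this fact uses neither \cite{GL} nor $\SL_2(\Z)$.

Our construction bears some resemblance to that of Popa and Vaes (\cite[Sections 3 and 4]{PV}), who extend an arbitrary free action of a group $K$ to a rigid action of $\F_\infty * K$. There, a fixed finite set of generators is responsible for rigidity. Further generators are added one by one, in free position, to deal with a countable list of requirements, and a separability argument, which we follow in Section \ref{sec.factors}, then exploits the rigidity. In our problem the group is given and no generators can be added to it, so we add coordinates to the space. They come in levels. Each level is read off from the previous one through a fixed finite family of group elements, and it absorbs one item of a countable list: either a coordinate of the prescribed action, or a coordinate of the space under construction. A loose analogue of free independence is the linear independence of the defining equations, which we deduce from Kesten's criterion.

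Several ingredients come from elsewhere. The equations at one level form a Tanner code with Reed--Solomon constraints (\cite{tanner}), analyzed by an eigenvalue bound as in \cite{SS}. The passage between levels is modelled on Shamir's secret sharing (\cite{shamir}). The fact that few coordinates per group element can encode many goes back to Ornstein and Weiss (\cite{OW}) for free groups. For all non-amenable groups, forms of it were proved by Seward (\cite{seward}) and, by linear algebra closer to ours, by Bartholdi (\cite{bartholdi}). The new point is that the encoding can survive the erasure of most neighbours and can be fed with its own coordinates, and that these two features together force the relative property (T).

The compact group is built in Section \ref{sec.basic}, and Theorem \ref{thm.modules} is proved in Section \ref{sec.relT}. The first two items of Theorem \ref{main-theorem} are proved in Section \ref{sec.quotient} and the third in Section \ref{sec.factors}.

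\section{Notations and preliminaries}

Probability spaces are standard and $\N = \{0,1,2,\ldots\}$. We write $\T = \R/\Z$ additively. For $x \in \T$, we denote by $|x|$ the distance from $x$ to $0$. For $x \in \T^m$, we put $|x| = \max_i |x_i|$. Every continuous homomorphism between tori is given by an integer matrix and is therefore Lipschitz.

If $Y$ is a compact metrizable abelian group, $\Yh$ is the countable group of characters $v : Y \to \T$, and $\langle v,y \rangle = \exp(2\pi i v(y))$. An action of $\Gamma$ on $Y$ by automorphisms makes $\Yh$ a $\Gamma$-module, with $(g \cdot v)(y) = v(g^{-1} \cdot y)$. We use three consequences of Pontryagin duality. A subgroup of $\Yh$ that separates the points of $Y$ equals $\Yh$. A closed subgroup of $Y$ with trivial annihilator equals $Y$. The annihilator of an intersection of closed subgroups is the sum of their annihilators.

\subsection*{Rigid inclusions}

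A pair of countable groups $H \subset \cG$ has the \emph{relative property (T)} if for every $\eps > 0$ there are a finite set $\cJ \subset \cG$ and a $\delta > 0$ with the following property. In any unitary representation $\pi$ of $\cG$, a unit vector $\xi$ with $\|\pi(g)\xi - \xi\| \leq \delta$ for all $g \in \cJ$ lies within $\eps$ of an $H$-invariant vector. This is equivalent to the usual definition (\cite{jolissaint}).

\begin{definition}[{\cite[Section 4]{P-Betti}}]
Let $(M,\tau)$ be a tracial von Neumann algebra. A von Neumann subalgebra $A \subset M$ is \emph{rigid} if for every $\eps > 0$ there are a finite set $\cJ \subset M$ and a $\delta > 0$ with the following property. If $\xi$ is a unit vector in a Hilbert $M$-$M$-bimodule, $\|x\xi - \xi x\| \leq \delta$ for all $x \in \cJ$, and both functionals $x \mapsto \langle x\xi,\xi\rangle$ and $x \mapsto \langle \xi x,\xi\rangle$ are within $\delta$ of $\tau$, then $\xi$ lies within $\eps$ of an $A$-central vector.
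\end{definition}

A countable m.p.\ equivalence relation $\cR$ on $X$ is called rigid if $\rL^\infty(X) \subset \rL(\cR)$ is rigid, where $\rL(\cR)$ is the von Neumann algebra of \cite{FM}. The next observation is standard (cf.\ \cite[Proposition 5.1]{P-Betti}).

\begin{lemma}\label{lem.transfer}
If $H \subset \cG$ has the relative property (T) and $\rho$ is a homomorphism from $\cG$ to the unitary group of $(M,\tau)$, then $\rho(H)'' \subset M$ is rigid.
\end{lemma}
\begin{proof}
On a Hilbert $M$-$M$-bimodule, consider the representation $\xi \mapsto \rho(g)\xi\rho(g)^*$ of $\cG$. Both module actions are normal, so its $H$-invariant vectors are $\rho(H)''$-central.
\end{proof}

\begin{remark}\label{rem.amenable}
An amenable tracial von Neumann algebra $M$ has no diffuse rigid subalgebra $A$. Indeed, the coarse bimodule $\rL^2(M) \otimes \rL^2(M)$ has almost central, almost tracial unit vectors (\cite{connes-inj}), but no non-zero $A$-central vector. This is why amenable groups have no rigid actions on non-atomic spaces.
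\end{remark}

\subsection*{A criterion for the relative property (T)}

A finite family $(s_1,\ldots,s_d)$ of group elements, possibly with repetitions, is called \emph{symmetric} if there is a permutation $a \mapsto \bar a$ of $\{1,\ldots,d\}$ with $s_{\bar a} = s_a^{-1}$. The following lemma is a version of the classical spectral measure argument for $\Z^2 \rtimes \SL_2(\Z)$ (\cite{burger}, \cite{shalom}; general criteria are in \cite{ioana-rel}, \cite{CT}).

\begin{lemma}\label{lem.drift}
Let a countable group $\Lambda$ act by automorphisms on a compact metrizable abelian group $Y$, and let $(s_1,\ldots,s_d)$ be a symmetric family in $\Lambda$. Suppose that $\cU \subset Y$ is an open neighbourhood of $0$ and $L : Y \to \R$ is a Borel function such that, for every $y \in \cU \setminus \{0\}$,
$$L(s_a^{-1} \cdot y) > L(y) \quad\text{for at least $3d/4$ indices $a$.}$$
Then $\Yh \subset \Yh \rtimes \Lambda$ has the relative property (T).
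\end{lemma}
\begin{proof}
For every $y \neq 0$ there is a $v \in \Yh$ with $|\langle v,y\rangle - 1| > 1$. By compactness, there is a finite set $F \subset \Yh$ such that $\sum_{v \in F} |\langle v,y\rangle - 1|^2 \geq 1$ for all $y \in Y \setminus \cU$.

Let $\pi$ be a unitary representation of $\Yh \rtimes \Lambda$, and let $\xi$ be a unit vector that is moved by at most $\delta$ by each element of $F \cup \{s_1,\ldots,s_d\}$. Let $Q$ be the projection valued measure on $Y$ associated with $\pi|_{\Yh}$ and put $\nu(B) = \langle Q(B)\xi,\xi\rangle$. Since $\pi(g)Q(B)\pi(g)^* = Q(g \cdot B)$ for $g \in \Lambda$, we have
$$\nu(Y \setminus \cU) \leq |F|\,\delta^2 \qquad\text{and}\qquad |\nu(s_a^{-1} \cdot B) - \nu(B)| \leq 2\delta$$
for all Borel sets $B$ and all $a$. Put
$$B_a^+ = \{y \mid L(s_a^{-1} \cdot y) > L(y)\} \; , \qquad B_a^- = \{y \mid L(s_a^{-1} \cdot y) < L(y)\} \; .$$
Then $s_a^{-1} \cdot B_a^+ = B_{\bar a}^-$. So the function $\sum_a (1_{B_a^+} - 1_{B_a^-})$ has $\nu$-integral at most $2d\delta$. This function vanishes at $0$, is at least $d/2$ on $\cU \setminus \{0\}$, and is at least $-d$ everywhere. Hence $\nu(\cU \setminus \{0\}) \leq 4\delta + 2|F|\delta^2$, and
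$$\|\xi - Q(\{0\})\xi\|^2 = \nu(Y \setminus \{0\}) \leq 4\delta + 3|F|\delta^2 \; .$$
The vector $Q(\{0\})\xi$ is $\Yh$-invariant.
\end{proof}

\subsection*{Expanding families}

Let $S = (s_1,\ldots,s_{20k})$ be a symmetric family in $\Gamma$, where $k \geq 1$, and let $\Om$ be a countable set with a right action of $\Gamma$. Define the operator $T_S$ on $\ell^2(\Om)$ by $(T_S \xi)(\om) = \sum_a \xi(\om s_a)$. We say that \emph{$S$ expands $\Om$} if $\|T_S\| \leq k$.

\begin{lemma}\label{lem.kesten}
Let $u$ be a unitary representation of a group and $S_0 = S_0^{-1}$ a finite subset with $\|\sum_{s \in S_0} u(s)\| < |S_0|$. Then the subgroup generated by $S_0$ contains a symmetric family $(s_1,\ldots,s_{20k})$ with $\|\sum_a u(s_a)\| \leq k$. In particular, every non-amenable subgroup of $\Gamma$ contains a family that expands $\Gamma$.
\end{lemma}
\begin{proof}
Take $r$ such that $\|\sum_{s \in S_0} u(s)\|^r \leq |S_0|^r/20$ and put $k = |S_0|^r$. List the products of all $r$-tuples of elements of $S_0$, and repeat this list $20$ times. The resulting family is symmetric and its sum is $20\,(\sum_{s \in S_0} u(s))^r$. By Kesten's theorem (\cite{kesten}), every non-amenable subgroup of $\Gamma$ contains a set $S_0$ satisfying the hypothesis for the right regular representation of $\Gamma$.
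\end{proof}

\begin{lemma}\label{lem.light}
Suppose that $S$ expands $\Om$. Let $F \subset \Om$ be finite and let $\cE \subset F \times \{1,\ldots,20k\}$ satisfy $|\cE| \geq 4k|F|$. For $\om' \in \Om$, put
$$\deg(\om') = |\{(\om,a) \in \cE \mid \om s_a = \om'\}| \; .$$
Then at least $3|F|$ points $\om'$ satisfy $1 \leq \deg(\om') \leq k$.
\end{lemma}
\begin{proof}
Let $B$ be the finite set of points of degree greater than $k$, and let $b$ be the sum of their degrees. Then $k|B| \leq b$ and
$$b \leq \langle 1_F, T_S 1_B \rangle \leq k\,|F|^{1/2}|B|^{1/2} \; .$$
So $b^2 \leq k|F|\,b$, that is, $b \leq k|F|$. The degrees of the points outside $B$ therefore add up to at least $3k|F|$, and each of them is at most $k$.
\end{proof}

\subsection*{Interpolation on tori}

We need Lagrange interpolation for polynomials whose coefficients lie in a torus. The use of cyclotomic units to interpolate over an arbitrary abelian group is borrowed from \cite{DF}.

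\begin{lemma}\label{lem.interpolation}
For every $k \geq 1$ there are a torus $G = \T^r$ with $r \geq 1$, endomorphisms $\lambda_1,\ldots,\lambda_{20k}$ of $G$, and an integer $C \geq 2$ with the following properties. For $f = (f_0,\ldots,f_{m-1}) \in G^m$, write
$$f[a] = \sum_{i=0}^{m-1} \lambda_a^i f_i \in G \; .$$
\begin{enumerate}
\item Let $B \subset \{1,\ldots,20k\}$. The map $G^m \to G^B : f \mapsto (f[a])_{a \in B}$ is surjective if $|B| \leq m$ and bijective if $|B| = m$.
\item If $q \in G^{5k+1}$ and $p_1,\ldots,p_{20k} \in G^k$ satisfy $q[a] = p_a[a]$ for all $a$, then $C|p_a| \geq 2|q|$ for at least $15k$ indices $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a prime $\ell > 20k$ and a primitive $\ell$-th root of unity $\zeta$. Put $\lambda_a = 1 + \zeta + \cdots + \zeta^{a-1}$. For $a > b$, the difference $\lambda_a - \lambda_b = \zeta^b(\zeta^{a-b}-1)/(\zeta-1)$ is a unit of $\Z[\zeta]$, because $\zeta$ is a power of $\zeta^{a-b}$. Hence every Vandermonde matrix $(\lambda_a^i)_{a \in B,\, 0 \leq i < |B|}$ is invertible over $\Z[\zeta]$. A $\Z$-basis of $\Z[\zeta]$ represents this ring by integer matrices of size $r = \ell-1$, so that it acts on $G = \T^r$. This proves item 1.

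If $|B| = 5k+1$, the equations $q[a] = p_a[a]$, $a \in B$, express $q$ as the image of $(p_a)_{a \in B}$ under a homomorphism of tori that depends only on $B$. So there is an integer $C \geq 2$ such that $2|q| \leq C \max_{a \in B} |p_a|$ for all these finitely many sets $B$. Then at most $5k$ indices can satisfy $C|p_a| < 2|q|$.
\end{proof}

\section{Construction of the basic algebraic action}\label{sec.basic}

Fix a countable group $\Gamma$ and a non-empty countable collection of symmetric families
$$S_n = (s_{n,1},\ldots,s_{n,20k_n}) \; , \qquad n \in \cN \; ,$$
in $\Gamma$. One family suffices to produce a rigid action. The whole collection is needed only to treat all non-amenable subgroups at once.

For each $n$, apply Lemma \ref{lem.interpolation} to $k_n$. This gives a torus $G_n$, evaluation maps $f \mapsto f[a]$ and an integer $C_n$. We identify $\T$ with the first coordinate circle of $G_n$ and put $K_n = G_n^{k_n}$.

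An \emph{address} is a triple $(m,\chi,\gamma)$ with $m \in \cN$, $\chi \in \widehat{K_m}$ and $\gamma \in \Gamma$. There are countably many addresses. For every $n \in \cN$, choose a sequence of addresses $(m_{n,j},\chi_{n,j},\gamma_{n,j})$, indexed by the even numbers $j \in \N$, with two properties.
\begin{itemize}
\item[(A1)] For each coordinate function $\chi : K_n \to \T$ of the torus $K_n$, there is an even $j$ such that $(m_{n,j},\chi_{n,j},\gamma_{n,j}) = (n, C_n^{j+1}\chi, e)$.
\item[(A2)] Every address occurs in the sequence.
\end{itemize}
To do so, use the first $\dim K_n$ even numbers for (A1) and the others for (A2).

Let $\Om$ be a countable right $\Gamma$-set. We define two compact metrizable abelian groups, both products of circles.
\begin{itemize}
\item $P(\Om)$ consists of all families $x = (f_{n,j},p_{n,j})_{n \in \cN,\, j \in \N}$ of functions $f_{n,j} : \Om \to G_n^{4k_n}$ and $p_{n,j} : \Om \to K_n$.
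\item $W(\Om)$ consists of all families $w = (w_j)_{j \text{ odd}}$ of functions $w_j : \Om \to \T$.
\end{itemize}
Given $(x,w) \in P(\Om) \times W(\Om)$, put
$$o_{n,j}(\om) = \begin{cases} \chi_{n,j}\bigl(p_{m_{n,j},0}(\om\gamma_{n,j})\bigr) & \text{if $j$ is even,} \\ w_j(\om) & \text{if $j$ is odd,} \end{cases}$$
and form the concatenation
\begin{equation}\label{eq.q}
q_{n,j}(\om) = \bigl(f_{n,j}(\om),\, p_{n,j+1}(\om),\, o_{n,j}(\om)\bigr) \in G_n^{5k_n+1} \; .
\end{equation}
We define $Y(\Om) \subset P(\Om) \times W(\Om)$ as the closed subgroup given by the equations
\begin{equation}\label{eq.code}
q_{n,j}(\om)[a] = p_{n,j}(\om s_{n,a})[a] \qquad (n \in \cN,\; j \in \N,\; \om \in \Om,\; 1 \leq a \leq 20k_n) \; .
\end{equation}
Thus $q_{n,j}(\om)$ is a polynomial that can be recovered from the values of $p_{n,j}$ at any $5k_n+1$ of the $20k_n$ neighbours of $\om$. Its coefficients contain the next level $p_{n,j+1}(\om)$ and an output $o_{n,j}(\om)$. The remaining coefficients $f_{n,j}(\om)$ give the freedom needed to solve the equations.

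\begin{lemma}\label{lem.determined}
If $y \in Y(\Om)$ satisfies $p_{n,0} = 0$ for all $n \in \cN$, then $y = 0$.
\end{lemma}
\begin{proof}
If $p_{n,j} = 0$, then $q_{n,j} = 0$ by \eqref{eq.code} and item 1 of Lemma \ref{lem.interpolation}. So $f_{n,j}$, $p_{n,j+1}$ and $o_{n,j}$ vanish. The lemma follows by induction on $j$.
\end{proof}

Put $E(\Om) = \prod_{(n,j,\om)} G_n^{20k_n}$. Let $\Phi : P(\Om) \times W(\Om) \to E(\Om)$ be the continuous homomorphism whose $(n,j,\om,a)$-component is the left side of \eqref{eq.code} minus the right side. So $Y(\Om) = \Ker \Phi$. Write $\Phi_0(x) = \Phi(x,0)$.

A character $c$ of $E(\Om)$ is a finitely supported family of characters $c(n,j,\om,a) \in \widehat{G_n}$. We denote by $\supp c$ the finite set of triples $(n,j,\om)$ such that $c(n,j,\om,a) \neq 0$ for some $a$. The following estimate is a quantitative form of the independence of the equations \eqref{eq.code}.

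\begin{lemma}\label{lem.main}
Assume that every $S_n$ expands $\Om$. Let $D \subset \cN \times \Om$ be finite. If $c$ is a character of $E(\Om)$ such that $c \circ \Phi_0$ depends only on the coordinates $p_{n,0}(\om)$ with $(n,\om) \in D$, then
$$|\supp c| \leq |D| \; .$$
\end{lemma}
\begin{proof}
Put $F_{n,j} = \{\om \mid (n,j,\om) \in \supp c\}$ and $\cE_{n,j} = \{(\om,a) \mid c(n,j,\om,a) \neq 0\}$. We examine the restriction of $c \circ \Phi_0$ to each coordinate of $P(\Om)$.

{\bf Step 1.} {\it We have $|\cE_{n,j}| \geq 4k_n|F_{n,j}|$.} The coordinate $f_{n,j}(\om)$ occurs only in $q_{n,j}(\om)$. Since $c \circ \Phi_0$ does not depend on it,
$$\sum_a c(n,j,\om,a)(f[a]) = 0 \quad\text{for all}\;\; f \in G_n^{4k_n} \; .$$
By item 1 of Lemma \ref{lem.interpolation}, the number of indices $a$ with $c(n,j,\om,a) \neq 0$ is either zero or greater than $4k_n$. This proves Step 1.

Apply Lemma \ref{lem.light} to $\cE_{n,j}$, and let $H_{n,j} \subset \Om$ be the set of points of degree between $1$ and $k_n$. Then $|H_{n,j}| \geq 3|F_{n,j}|$. For $\om' \in H_{n,j}$, the character
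\begin{equation}\label{eq.light}
K_n \to \T : p \mapsto - \sum_a c(n,j,\om' s_{n,a}^{-1},a)(p[a])
\end{equation}
has between $1$ and $k_n$ non-zero terms. It is therefore non-zero, again by Lemma \ref{lem.interpolation}. This character is the contribution of the right sides of \eqref{eq.code} to the restriction of $c \circ \Phi_0$ to the coordinate $p_{n,j}(\om')$.

{\bf Step 2.} {\it For $j \geq 1$, we have $3|F_{n,j}| \leq |F_{n,j-1}|$.} Let $\om' \in H_{n,j}$. On the left sides of \eqref{eq.code}, the coordinate $p_{n,j}(\om')$ occurs only in $q_{n,j-1}(\om')$. Since $c \circ \Phi_0$ does not depend on this coordinate, that occurrence must cancel \eqref{eq.light}. So $\om' \in F_{n,j-1}$. Hence $H_{n,j} \subset F_{n,j-1}$.

{\bf Step 3.} {\it We have $3\sum_n |F_{n,0}| \leq |\supp c| + |D|$.} For even $j$, call $(m_{n,j},\om\gamma_{n,j}) \in \cN \times \Om$ the target of the triple $(n,j,\om)$. On the left sides of \eqref{eq.code}, the coordinate $p_{m,0}(\om')$ occurs only in those $q_{n,j}(\om)$ for which $(n,j,\om)$ has target $(m,\om')$. Let $\om' \in H_{m,0}$. If $(m,\om') \notin D$, the character \eqref{eq.light} for this coordinate must be cancelled, so that $(m,\om')$ is the target of an element of $\supp c$. Each triple has at most one target. Hence $\sum_m |H_{m,0}| \leq |\supp c| + |D|$, which proves Step 3.

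By Step 2, $|\supp c| = \sum_{n,j} |F_{n,j}| \leq \frac{3}{2}\sum_n |F_{n,0}|$. With Step 3, this gives $2|\supp c| \leq |\supp c| + |D|$.
\end{proof}

\begin{proposition}\label{prop.onto}
If every $S_n$ expands $\Om$, then $\Phi_0$ is surjective, and so is the projection $\pr : Y(\Om) \to W(\Om)$.
\end{proposition}
\begin{proof}
The image of $\Phi_0$ is compact. By Lemma \ref{lem.main} with $D = \emptyset$, its annihilator is trivial. So $\Phi_0$ is surjective. Given $w \in W(\Om)$, choose $x$ with $\Phi_0(x) = -\Phi(0,w)$. Then $(x,w) \in Y(\Om)$.
\end{proof}

When $\Om = \Gamma$ with the right translation action, we simply write $P$, $W$, $E$ and $Y$. The group $\Gamma$ acts on these compact groups by left translation, for instance $(g \cdot w)_j(h) = w_j(g^{-1}h)$, and the maps $\Phi$ and $\pr$ are equivariant. We call $\Gamma \actson Y$ the \emph{basic action}. We put $Y_0 = \Ker \pr$ and identify this group with $\Ker \Phi_0$.

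The next proposition will give the mixing properties. Its proof uses the fact that a set which is moved by a bounded amount differs from an invariant set by a finite set (cf.\ \cite{BPP}).

\begin{proposition}\label{prop.mixing}
If every $S_n$ expands $\Gamma$, then every non-zero character of $Y_0$ has a finite stabilizer in $\Gamma$.
\end{proposition}
\begin{proof}
Let $v_0 \in \widehat{Y_0}$ be fixed by an infinite subgroup $\Sigma < \Gamma$. We prove that $v_0 = 0$. By Lemma \ref{lem.determined}, the coordinates $p_{n,0}(g)$ separate the points of $Y_0$. So $v_0$ extends to a character $v$ of $P$ that depends only on the $p_{n,0}(g)$ with $(n,g)$ in some finite set $D$.

For $h \in \Sigma$, the character $h \cdot v - v$ vanishes on $\Ker \Phi_0$. Since $\Phi_0$ is surjective, there is a unique $c_h \in \widehat{E}$ with $h \cdot v - v = c_h \circ \Phi_0$. By uniqueness and Lemma \ref{lem.main},
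$$c_{hh'} = c_h + h \cdot c_{h'} \qquad\text{and}\qquad |\supp c_h| \leq 2|D| \; .$$

Write $\widehat{E} = \bigoplus_{i \in J} B_i$, where $J = \cN \times \N \times \Gamma$ and $B_{(n,j,g)} = \widehat{G_n}^{\,20k_n}$. The group $\Sigma$ acts freely on $J$ by left translation in the last variable. It acts on the countable set $\cB = \{(i,b) \mid i \in J,\, b \in B_i\}$ by
$$h \cdot (i,b) = (h \cdot i,\, b + c_h(h \cdot i)) \; .$$
Under this action, $h$ maps the graph of $c \in \widehat{E}$ to the graph of $h \cdot c + c_h$. Let $\vphi_0$ be the indicator function of the graph of $0$. Then $\|h \cdot \vphi_0 - \vphi_0\|_2^2 \leq 4|D|$ for all $h \in \Sigma$. So $\Sigma$ acts isometrically, with a bounded orbit, on the affine Hilbert space $\vphi_0 + \ell^2_\R(\cB)$. It therefore has a fixed point $\vphi$.

The set $\{\vphi > 1/2\}$ is $\Sigma$-invariant and differs from the graph of $0$ by a finite set. The indices $i \in J$ above which it does not have exactly one point form a finite $\Sigma$-invariant subset of $J$. This subset is empty, because $\Sigma$ is infinite and acts freely. So $\{\vphi > 1/2\}$ is the graph of some $c \in \widehat{E}$, and $c = h \cdot c + c_h$ for all $h \in \Sigma$.

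It follows that the character $v + c \circ \Phi_0$ of $P$ is $\Sigma$-invariant. The set of coordinates on which it depends is finite and $\Sigma$-invariant, hence empty. So $v = -c \circ \Phi_0$, and $v_0 = 0$.
\end{proof}

\section{Modules with the relative property (T)}\label{sec.relT}

We keep the notation of Section \ref{sec.basic}. The following theorem needs no expansion hypothesis. Expansion serves to make $Y$ large, through Proposition \ref{prop.onto}.

\begin{theorem}\label{thm.relT}
If a subgroup $\Lambda < \Gamma$ contains one of the families $S_n$, then $\Yh$ is a finitely generated $\Lambda$-module and $\Yh \subset \Yh \rtimes \Lambda$ has the relative property (T).
\end{theorem}
\begin{proof}
Fix such an $n$ and write $k$, $C$, $s_a$, $p_j$, $q_j$, $o_j$ for $k_n$, $C_n$, $s_{n,a}$, $p_{n,j}$, $q_{n,j}$, $o_{n,j}$. Define continuous functions on $Y$ by
$$L_1(y) = \sup_{j \in \N} C^{-j-1}|q_j(e)| \qquad\text{and}\qquad L(y) = \max\{|p_0(e)|, L_1(y)\} \; .$$
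The supremum is attained, because $|q_j(e)| \leq 1/2$ and $C \geq 2$. By \eqref{eq.q}, we have $|p_j(g)| \leq |q_{j-1}(g)|$ for $j \geq 1$. Therefore
\begin{equation}\label{eq.lower}
L(g^{-1} \cdot y) \geq C^{-j}|p_j(g)| \quad\text{for all}\;\; g \in \Gamma,\; j \in \N \; .
\end{equation}

{\bf Step 1.} {\it If $L_1(y) = 0$, then $y = 0$.} In this case $o_j(e) = 0$ for all $j$. By (A2), we get $\chi(p_{m,0}(\gamma)) = 0$ for every address $(m,\chi,\gamma)$. So $p_{m,0} = 0$ for all $m \in \cN$, and Lemma \ref{lem.determined} applies.

This already gives finite generation. If $p_0$ vanishes on $\Lambda$, the induction in the proof of Lemma \ref{lem.determined} shows that all $q_j$ vanish on $\Lambda$, so that $y = 0$. Hence the $\Lambda$-translates of the finitely many coordinates of $p_0(e)$ separate the points of $Y$, and they generate $\Yh$.

{\bf Step 2.} {\it There is an open neighbourhood $\cU$ of $0$ on which $L = L_1$.} For each coordinate function $\chi$ of $K_n$, let $j(\chi)$ be the index given by (A1). Let $\cU$ be the set of $y \in Y$ such that $C^{j(\chi)+1}|\chi(p_0(e))| < 1/2$ for all these finitely many $\chi$. For $y \in \cU$ and $j = j(\chi)$, we have
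$$|q_j(e)| \geq |o_j(e)| = |C^{j+1}\chi(p_0(e))| = C^{j+1}|\chi(p_0(e))| \; .$$
Taking the maximum over $\chi$ gives $L_1(y) \geq |p_0(e)|$.

{\bf Step 3.} {\it If $y \in \cU \setminus \{0\}$, then $L(s_a^{-1} \cdot y) \geq 2L(y) > 0$ for at least $15k$ indices $a$.} By Steps 1 and 2, there is a $j$ with $L(y) = C^{-j-1}|q_j(e)| > 0$. By \eqref{eq.code} and item 2 of Lemma \ref{lem.interpolation}, at least $15k$ indices $a$ satisfy $C|p_j(s_a)| \geq 2|q_j(e)|$. For these indices, \eqref{eq.lower} gives
$$L(s_a^{-1} \cdot y) \geq C^{-j}|p_j(s_a)| \geq 2C^{-j-1}|q_j(e)| = 2L(y) \; .$$

The theorem now follows from Lemma \ref{lem.drift} with $d = 20k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.modules}]
Let $(S_n)_{n \in \cN}$ be the countable collection of all symmetric families that expand $\Gamma$. By Lemma \ref{lem.kesten}, every non-amenable subgroup $\Lambda < \Gamma$ contains one of them. So Theorem \ref{thm.relT} applies to every such $\Lambda$.

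By Proposition \ref{prop.onto}, we may view $\Wh$ as a submodule of $\Yh$, with quotient $\widehat{Y_0}$. The module $\Wh$ is the free $\Z[\Gamma]$-module of countably infinite rank. So $U \cong \Wh/U_0$ for some submodule $U_0 \subset \Wh$. Put $V = \Yh/U_0$. Then $V$ is finitely generated and contains $U$. The relative property (T) passes to the quotient pair $V \subset V \rtimes \Lambda$. Finally, $V/U \cong \widehat{Y_0}$, so that the statement about stabilizers is Proposition \ref{prop.mixing}.
\end{proof}

\section{Rigid actions with prescribed quotient}\label{sec.quotient}

Let $\mu$ be a $\Gamma$-invariant probability measure on $Y$. There is a homomorphism $\rho_\mu$ from $\Yh \rtimes \Gamma$ to the unitary group of $\rL^\infty(Y,\mu) \rtimes \Gamma$ which sends $v \in \Yh$ to the function $\langle v,\cdot\,\rangle$ and $g \in \Gamma$ to the canonical unitary $u_g$. We have $\rho_\mu(\Yh)'' = \rL^\infty(Y,\mu)$. By Theorem \ref{thm.relT} and Lemma \ref{lem.transfer}, the action $\Lambda \actson (Y,\mu)$ is rigid whenever $\Lambda$ contains one of the $S_n$. This holds for \emph{every} invariant measure $\mu$, so it only remains to choose the measure.

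Any Borel action of $\Gamma$ on a standard Borel space $Z$ has an equivariant Borel injection into $W$. Indeed, take a Borel injection $\iota : Z \to \T$ and put
\begin{equation}\label{eq.theta}
\theta : Z \to W : \theta(z)_j(g) = \iota(g^{-1} \cdot z) \quad\text{for all odd $j$ and all $g \in \Gamma$.}
\end{equation}

\begin{theorem}\label{thm.actions}
Let $\Gamma$ be non-amenable and let $\Gamma \actson Y$ be the basic action built from all symmetric families that expand $\Gamma$. Given an ergodic m.p.\ action $\Gamma \actson (Z,\eta)$, there are distinct invariant probability measures $\mu_t$, $0 < t < 1$, on $Y$ such that each action $\Gamma \actson (Y,\mu_t)$ is free and ergodic and satisfies the first two items of Theorem \ref{main-theorem}.
\end{theorem}
\begin{proof}
Consider the diagonal action of $\Gamma$ on $Z' = Z \times \{0,1\}^\Gamma$, with the invariant measures
$$\eta_t = \eta \times \bigl(t\delta_0 + (1-t)\delta_1\bigr)^\Gamma \; .$$
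The Bernoulli action of the infinite group $\Gamma$ is essentially free, and its representation on the functions of mean zero is contained in a multiple of the regular representation. So $\Gamma \actson (Z',\eta_t)$ is essentially free. By Fell's absorption principle, $\rL^2(Z',\eta_t) \ominus \rL^2(Z,\eta)$ is also contained in a multiple of the regular representation.

Let $\theta : Z' \to W$ be as in \eqref{eq.theta}. By Proposition \ref{prop.onto}, we have $W = Y/Y_0$. For $w \in W$, let $m_w$ be the $Y_0$-invariant probability measure on the coset $\pr^{-1}(w)$. The map $w \mapsto m_w$ is continuous and $\Gamma$-equivariant. Define
$$\mu_t = \int_{Z'} m_{\theta(z)} \, d\eta_t(z) \; .$$
This measure is invariant under $\Gamma$ and under translation by $Y_0$, and $\pr_*\mu_t = \theta_*\eta_t$. Since $\theta$ is injective, the measures $\mu_t$ are distinct and $\Gamma \actson (Z',\eta_t)$ is a quotient of $\Gamma \actson (Y,\mu_t)$. In particular, the latter action is essentially free. Its restriction to any non-amenable subgroup is rigid, by Lemma \ref{lem.kesten} and the first paragraph of this section.

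Decompose $\rL^2(Y,\mu_t) = \bigoplus_{v \in \widehat{Y_0}} \cH_v$ into eigenspaces for the translation action of $Y_0$. Then $\cH_0 = \rL^2(Z',\eta_t)$, and $g \in \Gamma$ maps $\cH_v$ onto $\cH_{g \cdot v}$. By Proposition \ref{prop.mixing}, the representation on $\bigoplus_{v \neq 0} \cH_v$ is a direct sum of representations induced from finite subgroups. Each of these is contained in a multiple of the regular representation. Hence so is $\rL^2(Y,\mu_t) \ominus \rL^2(Z,\eta)$. This space then has no non-zero invariant vector, so that $\mu_t$ is ergodic. If $Z$ is a point, the action is mixing, and it has spectral gap because $\Gamma$ is non-amenable.
\end{proof}

The construction also applies to equivalence relations, through the $\Gamma$-sets $\Om \neq \Gamma$. A \emph{class-bijective extension} of a countable m.p.\ equivalence relation on $(Z,\eta)$ is a countable m.p.\ equivalence relation on some $(X,\mu)$, together with a m.p.\ map $X \to Z$ that sends almost every class bijectively onto a class.

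\begin{theorem}\label{thm.relations}
An ergodic countable m.p.\ equivalence relation $\cR$ on a non-atomic probability space $(Z,\eta)$ has an ergodic rigid class-bijective extension if and only if it is non-amenable.
\end{theorem}
\begin{proof}
If $\cR$ is amenable, it is hyperfinite (\cite{CFW}). Then so are its class-bijective extensions, and Remark \ref{rem.amenable} applies. Assume that $\cR$ is non-amenable.

{\bf Step 1.} {\it Choice of a family.} The full group $[\cR]$ acts on $\rL^2(\cR)$ by $(u(s)\xi)(z,z') = \xi(s^{-1}z,z')$. We claim that $\|\sum_{s \in S_0} u(s)\| < |S_0|$ for some finite symmetric set $S_0 \subset [\cR]$.

Suppose not. These self-adjoint operators preserve positivity of functions, so their norm is the maximum of their spectrum. Hence $u$ has almost invariant unit vectors, and there is a state $\vphi$ on $\B(\rL^2(\cR))$ that is invariant under all $\Ad u(s)$. View $\rL^\infty(Z) \subset \rL^\infty(\cR)$ through the first variable. By ergodicity, any two subsets of $Z$ of equal measure are conjugate under $[\cR]$. So $\vphi(1_B)$ is an additive increasing function of $\eta(B)$, and therefore equals $\eta(B)$. The formula
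$$\int_Z \mathsf{m}(F)\, b \, d\eta = \vphi(Fb) \qquad (F \in \rL^\infty(\cR),\; b \in \rL^\infty(Z))$$
now defines an $[\cR]$-equivariant conditional expectation $\mathsf{m} : \rL^\infty(\cR) \to \rL^\infty(Z)$. This means that $\cR$ is amenable (\cite{CFW}), and the claim is proved.

Lemma \ref{lem.kesten} gives a symmetric family $S = (s_1,\ldots,s_{20k})$ in $[\cR]$ with $\|\sum_a u(s_a)\| \leq k$. By \cite{FM}, after discarding a null set, $\cR$ is the orbit relation of a Borel action of a countable group $\Gamma < [\cR]$ containing $S$. Write $\Sigma_z = \Stab z$. The space $\rL^2(\cR)$ is the direct integral of the spaces $\ell^2(\Gamma \cdot z)$, and the map $\Sigma_z g \mapsto g^{-1} \cdot z$ identifies $\Sigma_z \backslash \Gamma$ with $\Gamma \cdot z$. After discarding an invariant null set, we may therefore assume that $S$ expands $\Sigma_z \backslash \Gamma$ for every $z \in Z$.

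{\bf Step 2.} {\it Choice of a measure.} Let $\Gamma \actson Y$ be the basic action built from the single family $S$, and let $\theta : Z \to W$ be as in \eqref{eq.theta}. The groups $Y(\Sigma_z \backslash \Gamma)$ and $W(\Sigma_z \backslash \Gamma)$ are the groups of $\Sigma_z$-fixed points in $Y$ and $W$. Since $\theta(z)$ is fixed by $\Sigma_z$, Proposition \ref{prop.onto} shows that
$$X_z = \{y \in Y \mid \pr(y) = \theta(z) \;\;\text{and}\;\; h \cdot y = y \;\text{for all}\; h \in \Sigma_z\}$$
is non-empty. It is a coset of the compact group of $\Sigma_z$-fixed points in $Y_0$. Let $m_z$ be the Haar probability measure of this coset. Since $g \cdot X_z = X_{g \cdot z}$, we have $g_* m_z = m_{g \cdot z}$.

We check that $z \mapsto m_z$ is Borel. A character $v \in \Yh$ is constant on $X_z$ exactly when it can be written as a finite sum
$$v = v' \circ \pr + \sum_i (h_i \cdot v_i - v_i) \quad\text{with}\;\; v' \in \Wh,\; v_i \in \Yh,\; h_i \in \Sigma_z \; .$$
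In that case $\int \langle v,y\rangle \, dm_z(y) = \langle v',\theta(z)\rangle$. Otherwise the integral is zero. There are only countably many such expressions with $h_i \in \Gamma$, and each set $\{z \mid h \in \Sigma_z\}$ is Borel. So the Fourier coefficients of $m_z$ are Borel functions of $z$.

The measure $\int_Z m_z \, d\eta(z)$ is $\Gamma$-invariant, projects to $\theta_*\eta$, and is concentrated on the invariant Borel set
$$X = \{y \in Y \mid \pr(y) \in \theta(Z) \;\;\text{and}\;\; \Stab y = \Stab \pr(y)\} \; .$$
Since $\theta_*\eta$ is ergodic, almost every ergodic component $\mu$ has the same three properties. Fix such a $\mu$, and let $\widetilde{\cR}$ be the orbit relation of $\Gamma \actson (X,\mu)$. The equivariant map $\theta^{-1} \circ \pr$ preserves stabilizers, so it makes $\widetilde{\cR}$ a class-bijective extension of $\cR$. The group $\Yh \rtimes \Gamma$ maps to the unitary group of $\rL(\widetilde{\cR})$, and the image of $\Yh$ generates $\rL^\infty(X,\mu)$. By Theorem \ref{thm.relT} and Lemma \ref{lem.transfer}, the relation $\widetilde{\cR}$ is rigid.
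\end{proof}

\section{The associated II$_1$ factors}\label{sec.factors}

We return to the setting of Theorem \ref{thm.actions}. Write $\cG = \Yh \rtimes \Gamma$, $M_t = \rL^\infty(Y,\mu_t) \rtimes \Gamma$ and $\rho_t = \rho_{\mu_t}$. Each $M_t$ is a II$_1$ factor generated by $\rho_t(\cG)$. The next proof follows Step 1 in the proof of \cite[Theorem 4.1]{PV}. Separability arguments of this kind go back to \cite{connes}, and they were applied to embeddings in \cite{ozawa} and \cite{NPS}.

\begin{lemma}\label{lem.separability}
Let $N$ be a separable II$_1$ factor. There are at most countably many $t$ such that $M_t$ embeds into an amplification of $N$.
\end{lemma}
\begin{proof}
Put $N^\infty = \B(\ell^2(\N)) \ovt N$. Suppose that for uncountably many $t$ there are a non-zero finite projection $r_t \in N^\infty$ and a normal unital embedding $\beta_t : M_t \to r_t N^\infty r_t$. Write $b_t(g) = \beta_t(\rho_t(g))$ for $g \in \cG$, so that $b_t(e) = r_t$.

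Let $\cJ \subset \cG$ and $0 < \delta < 1$ be given by the relative property (T) of $\Yh \subset \cG$ for $\eps = 1/2$. We may assume that $e \in \cJ$. Since $\rL^2(N^\infty)$ is separable, we can find $t \neq t'$ such that
$$\|b_t(g) - b_{t'}(g)\|_2 \leq \tfrac{1}{2}\,\delta\,\|r_t\|_2 \quad\text{for all}\;\; g \in \cJ \; .$$
Consider the unitary representation $\pi(g)\xi = b_t(g)\,\xi\, b_{t'}(g)^*$ of $\cG$ on $r_t \rL^2(N^\infty) r_{t'}$, and the vector $\xi = r_t r_{t'}$. We have $\|\xi\|_2 \geq \frac{1}{2}\|r_t\|_2$ and
$$\|\pi(g)\xi - \xi\|_2 = \|r_t(b_t(g) - b_{t'}(g))r_{t'}\|_2 \leq \delta\|\xi\|_2 \quad\text{for all}\;\; g \in \cJ \; .$$
So there is a non-zero $\Yh$-invariant vector $\xi_0$. The equality $\beta_t(F)\xi_0 = \xi_0\beta_{t'}(F)$ holds for the functions $F = \langle v,\cdot\,\rangle$. It therefore holds for all continuous functions on $Y$ and, by normality, for all bounded Borel functions. Distinct ergodic invariant measures are mutually singular, so there is a Borel set $B \subset Y$ with $\mu_t(B) = 1$ and $\mu_{t'}(B) = 0$. Taking $F = 1_B$ gives $\xi_0 = 0$, a contradiction.
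\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}]
Let $\cE \subset (0,1)^2$ be the set of pairs $(t,t')$ such that $M_t$ embeds into an amplification of $M_{t'}$. We claim that $\cE$ is analytic.

Let $\tau_t$ be the trace on the full group C$^*$-algebra $C^*(\cG)$ defined by $\rho_t$. By the formula for $\mu_t$, it is a Borel function of $t$. We have $(t,t') \in \cE$ if and only if, for some $m$, there are contractions $x_g \in \M_m(\C) \otimes M_{t'}$, $g \in \cG$, satisfying
$$x_g x_h = x_{gh} \; , \qquad x_g^* = x_{g^{-1}} \; , \qquad \Tr(x_e) > 0 \; , \qquad \Tr(x_g) = \tau_t(g)\Tr(x_e) \; .$$
Fix a countable norm dense subset of the unit ball of $\M_m(\C) \otimes C^*(\cG)$. By Kaplansky's density theorem, each $x_g$ is the limit of a sequence from this subset that is Cauchy for the $2$-norm defined by $\tau_{t'}$. The Cauchy condition and the four displayed conditions are Borel in $t$, $t'$ and these sequences. This proves the claim.

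In particular, $\cE$ has the Baire property. By Lemma \ref{lem.separability}, its section at each $t'$ is countable. By the Kuratowski--Ulam theorem, $\cE$ is meager. Mycielski's theorem then gives a Cantor set $I \subset (0,1)$ such that $(t,t') \notin \cE$ for all distinct $t,t' \in I$ (see \cite[8.41, 19.1 and 21.6]{kechris}). By Theorem \ref{thm.actions} and Lemma \ref{lem.separability}, the actions $\Gamma \actson (Y,\mu_t)$, $t \in I$, have all the required properties.
\end{proof}

Recall from \cite[Definition 6.1]{P-Betti} that a Cartan subalgebra $A$ of a II$_1$ factor $M$ is HT if $M$ has property H relative to $A$ and there is a subalgebra $A_0 \subset A$ that is rigid in $M$ and satisfies $A_0' \cap M = A$. For a free ergodic action, $\rL^\infty(X) \rtimes \Gamma$ has property H relative to $\rL^\infty(X)$ if and only if $\Gamma$ has the Haagerup property (\cite[Section 3]{P-Betti}).

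\begin{corollary}\label{cor.factors}
Let $\Gamma$ be a countably infinite group and $R$ the hyperfinite II$_1$ factor.
\begin{enumerate}
\item If $\Gamma$ has property (T), it has continuum many free mixing actions whose II$_1$ factors have property (T), in the sense of \cite{CJ}, and are pairwise not stably isomorphic.
\item The group $\Gamma$ has a free ergodic m.p.\ action for which $\rL^\infty(X)$ is an HT Cartan subalgebra of $\rL^\infty(X) \rtimes \Gamma$ if and only if $\Gamma$ is non-amenable and has the Haagerup property.
\item The group $\Gamma$ has an outer action on $R$ for which $R \subset R \rtimes \Gamma$ is rigid if and only if $\Gamma$ is non-amenable.
\end{enumerate}
\end{corollary}
\begin{proof}
1. An infinite property (T) group is non-amenable. Take $Z$ to be a point. Since $\Yh \subset \cG$ has the relative property (T) and $\cG/\Yh = \Gamma$ has property (T), the group $\cG$ has property (T). By Lemma \ref{lem.transfer}, so does $M_t = \rho_t(\cG)''$.

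2. This follows from Theorem \ref{main-theorem} and Remark \ref{rem.amenable}, because a subalgebra $A_0$ with $A_0' \cap M = A$ is diffuse.

3. Non-amenability is necessary by Remark \ref{rem.amenable}. Conversely, let $\Gamma$ be non-amenable and put $V = \Yh$. This group is infinite, since it contains $\Wh$. Apply Theorem \ref{thm.actions} to the non-amenable group $\cG = V \rtimes \Gamma$ in place of $\Gamma$. We get a compact group $Y'$ with dual $V'$ and a free mixing action $\cG \actson (Y',\mu')$. Put
$$B = \rL^\infty(Y',\mu') \rtimes V \qquad\text{and}\qquad M = \rL^\infty(Y',\mu') \rtimes \cG = B \rtimes \Gamma \; .$$
The infinite abelian group $V$ acts freely and ergodically, so $B \cong R$. Since $\cG$ acts freely, $B' \cap M = \C 1$. Hence the action of $\Gamma$ on $B$ is outer.

Both $V$ and $V'$ have the relative property (T) in $V' \rtimes \cG$. Suppose that a vector lies within $\eps$ of a $V$-invariant vector and within $\eps$ of a $V'$-invariant vector. Then every element of the subgroup $V'V$ moves it by at most $4\eps$, so that it lies within $4\eps$ of a $V'V$-invariant vector. Thus $V'V \subset V' \rtimes \cG$ has the relative property (T). The image of $V'V$ generates $B$, and Lemma \ref{lem.transfer} shows that $B \subset M$ is rigid.
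\end{proof}

\begin{thebibliography}{99}\setlength{\itemsep}{-1mm}\setlength{\parsep}{0mm}\small

\bibitem{bartholdi} {\sc L. Bartholdi}, Amenability of groups is characterized by Myhill's theorem (with an appendix by D. Kielak). {\it J. Eur. Math. Soc.} {\bf 21} (2019), 3191--3197.

\bibitem{bouljihad} {\sc M. Bouljihad}, Existence of rigid actions for finitely-generated non-amenable linear groups. Preprint, 2016.

\bibitem{BHI} {\sc L. Bowen, D. Hoff and A. Ioana}, von Neumann's problem and extensions of non-amenable equivalence relations. {\it Groups Geom. Dyn.} {\bf 12} (2018), 399--448.

\bibitem{BPP} {\sc L. Brailovsky, D.V. Pasechnik and C.E. Praeger}, Subsets close to invariant subsets for group actions. {\it Proc. Amer. Math. Soc.} {\bf 123} (1995), 2283--2295.

\bibitem{burger} {\sc M. Burger}, Kazhdan constants for $\SL(3,\Z)$. {\it J. Reine Angew. Math.} {\bf 413} (1991), 36--67.

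\bibitem{connes-inj} {\sc A. Connes}, Classification of injective factors. {\it Ann. of Math.} {\bf 104} (1976), 73--115.

\bibitem{connes} {\sc A. Connes}, A factor of type II$_1$ with countable fundamental group. {\it J. Operator Theory} {\bf 4} (1980), 151--153.

\bibitem{CFW} {\sc A. Connes, J. Feldman and B. Weiss}, An amenable equivalence relation is generated by a single transformation. {\it Ergodic Theory Dynam. Systems} {\bf 1} (1981), 431--450.

\bibitem{CJ} {\sc A. Connes and V. Jones}, Property T for von Neumann algebras. {\it Bull. London Math. Soc.} {\bf 17} (1985), 57--62.

\bibitem{CT} {\sc Y. de Cornulier and R. Tessera}, A characterization of relative Kazhdan property T for semidirect products with abelian groups. {\it Ergodic Theory Dynam. Systems} {\bf 31} (2011), 793--805.

\bibitem{DF} {\sc Y. Desmedt and Y. Frankel}, Perfect homomorphic zero-knowledge threshold schemes over any finite abelian group. {\it SIAM J. Discrete Math.} {\bf 7} (1994), 667--679.

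\bibitem{epstein} {\sc I. Epstein}, Orbit inequivalent actions of non-amenable groups. {\tt arXiv:0707.4215}

\bibitem{FM} {\sc J. Feldman and C.C. Moore}, Ergodic equivalence relations, cohomology, and von Neumann algebras I, II. {\it Trans. Amer. Math. Soc.} {\bf 234} (1977), 289--324, 325--359.

\bibitem{fernos} {\sc T. Fern\'os}, Relative property (T) and linear groups. {\it Ann. Inst. Fourier} {\bf 56} (2006), 1767--1804.

\bibitem{gab} {\sc D. Gaboriau}, Free product actions with relative property (T) and trivial outer automorphism groups. {\it J. Funct. Anal.} {\bf 260} (2011), 414--427.

\bibitem{GL} {\sc D. Gaboriau and R. Lyons}, A measurable-group-theoretic solution to von Neumann's problem. {\it Invent. Math.} {\bf 177} (2009), 533--540.

\bibitem{GP} {\sc D. Gaboriau and S. Popa}, An uncountable family of nonorbit equivalent actions of $\F_n$. {\it J. Amer. Math. Soc.} {\bf 18} (2005), 547--559.

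\bibitem{gardella-lupini} {\sc E. Gardella and M. Lupini}, The complexity of conjugacy, orbit equivalence, and von Neumann equivalence of actions of nonamenable groups. {\tt arXiv:1708.01327}

\bibitem{ioana-rel} {\sc A. Ioana}, Relative property (T) for the subequivalence relations induced by the action of $\SL_2(\Z)$ on $\T^2$. {\it Adv. Math.} {\bf 224} (2010), 1589--1617.

\bibitem{ioana-oe} {\sc A. Ioana}, Orbit inequivalent actions for groups containing a copy of $\F_2$. {\it Invent. Math.} {\bf 185} (2011), 55--73.

\bibitem{IS} {\sc A. Ioana and Y. Shalom}, Rigidity for equivalence relations on homogeneous spaces. {\it Groups Geom. Dyn.} {\bf 7} (2013), 403--417.

\bibitem{IV} {\sc A. Ioana and S. Vaes}, Rigid actions need not be strongly ergodic. {\it J. Ramanujan Math. Soc.} {\bf 27} (2012), 469--476.

\bibitem{jolissaint} {\sc P. Jolissaint}, On property (T) for pairs of topological groups. {\it Enseign. Math.} {\bf 51} (2005), 31--45.

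\bibitem{kechris} {\sc A.S. Kechris}, Classical descriptive set theory. {\it Graduate Texts in Mathematics} {\bf 156}. Springer-Verlag, New York, 1995.

\bibitem{kesten} {\sc H. Kesten}, Full Banach mean values on countable groups. {\it Math. Scand.} {\bf 7} (1959), 146--156.

\bibitem{NPS} {\sc R. Nicoara, S. Popa and R. Sasyk}, On II$_1$ factors arising from $2$-cocycles of $w$-rigid groups. {\it J. Funct. Anal.} {\bf 242} (2007), 230--246.

\bibitem{OW} {\sc D. Ornstein and B. Weiss}, Entropy and isomorphism theorems for actions of amenable groups. {\it J. Analyse Math.} {\bf 48} (1987), 1--141.

\bibitem{ozawa} {\sc N. Ozawa}, There is no separable universal II$_1$-factor. {\it Proc. Amer. Math. Soc.} {\bf 132} (2004), 487--490.

\bibitem{P-Betti} {\sc S. Popa}, On a class of type II$_1$ factors with Betti numbers invariants. {\it Ann. of Math.} {\bf 163} (2006), 809--899.

\bibitem{PV} {\sc S. Popa and S. Vaes}, Actions of $\F_\infty$ whose II$_1$ factors and orbit equivalence relations have prescribed fundamental group. {\it J. Amer. Math. Soc.} {\bf 23} (2010), 383--403.

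\bibitem{seward} {\sc B. Seward}, Every action of a nonamenable group is the factor of a small action. {\it J. Mod. Dyn.} {\bf 8} (2014), 251--270.

\bibitem{shalom} {\sc Y. Shalom}, Bounded generation and Kazhdan's property (T). {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 90} (1999), 145--168.

\bibitem{shamir} {\sc A. Shamir}, How to share a secret. {\it Comm. ACM} {\bf 22} (1979), 612--613.

\bibitem{SS} {\sc M. Sipser and D.A. Spielman}, Expander codes. {\it IEEE Trans. Inform. Theory} {\bf 42} (1996), 1710--1722.

\bibitem{tanner} {\sc R.M. Tanner}, A recursive approach to low complexity codes. {\it IEEE Trans. Inform. Theory} {\bf 27} (1981), 533--547.

\bibitem{valette} {\sc A. Valette}, Group pairs with property (T), from arithmetic lattices. {\it Geom. Dedicata} {\bf 112} (2005), 183--196.

\end{thebibliography}
\end{document}
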